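\documentclass[12pt]{amsart}
\usepackage{amssymb}
\usepackage[T1]{fontenc}

\swapnumbers
\newtheorem{thm}{Theorem}[subsection]
\newtheorem{propose}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\NS}{\operatorname{NS}}
\newcommand{\Pic}{\operatorname{Pic}}
\newcommand{\Alb}{\operatorname{Alb}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Mor}{\operatorname{Mor}}
\newcommand{\Gal}{\operatorname{Gal}}
\newcommand{\Sym}{\operatorname{Sym}}
\newcommand{\Conf}{\operatorname{Conf}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
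\newcommand{\cF}{\mathcal{F}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cY}{\mathcal{Y}}
\renewcommand{\phi}{\varphi}
\renewcommand{\bar}{\overline}
\numberwithin{equation}{subsection}

\begin{document}

\title{On algebraic representatives in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every odd prime $p$, we give a product of four curves over a separably
closed field of characteristic $p$ whose algebraically trivial $1$-cycles have
no universal regular homomorphism to an abelian variety. After inverting $p$,
the same holds over every algebraically closed field of characteristic $p$ and
transcendence degree at least $11$.

\medskip
\noindent{\sc R\'esum\'e.} Pour tout nombre premier impair $p$, nous donnons un
produit de quatre courbes sur un corps s\'eparablement clos de caract\'eristique
$p$ dont les $1$-cycles alg\'ebriquement triviaux n'ont pas d'homomorphisme
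r\'egulier universel vers une vari\'et\'e ab\'elienne. Apr\`es inversion de $p$, il
en va de m\^eme sur tout corps alg\'ebriquement clos de caract\'eristique $p$ et
de degr\'e de transcendance au moins $11$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section*{Introduction}

This article deals with the search for an algebraic substitute for
intermediate Jacobians in positive characteristic.

Here is the problem. Let $X$ be a smooth projective variety over a separably
closed field $k$. By a \emph{family} we mean a triple $(S,s_0,\zeta)$, where
$S$ is a smooth connected projective $k$-variety, $s_0\in S(k)$ and
$\zeta\in\CH^i(X\times S)$. The classes $\zeta_s-\zeta_{s_0}$, for all
families and all $s\in S(k)$, generate the group $A^i(X)$ of algebraically
trivial cycles. A homomorphism $\phi:A^i(X)\to A'(k)$, with $A'$ an abelian
variety, is \emph{regular} if for every family the map
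$s\mapsto\phi(\zeta_s-\zeta_{s_0})$ comes from a morphism $S\to A'$. An
initial regular homomorphism is called an \emph{algebraic representative}.

The question of its existence goes back to Samuel \cite{samuel}. For $k$
algebraically closed, the Picard and Albanese varieties answer it when $i=1$
and $i=\dim X$. H.~Saito \cite{saito} reduced it to bounding the dimension of
the surjective regular homomorphisms, and Murre \cite{murre} found such a
bound for $i=2$; see \cite{kahn} for a correction and \cite{ACMV} for other
base fields. For $i=3$, Ottem and Suzuki \cite{OS} showed that the complex
Abel--Jacobi map need not be universal, and Kahn conjectured that
representatives may fail to exist (\cite[Conj.~1]{kahn}, see also \cite{CH}).
We know of no earlier case of non-existence in positive characteristic.

\bigskip
Let $p$ be an odd prime and let $u,v,t,a_1,\dots,a_8$ be algebraically
independent over $\F_p$. Write $E_c$ for the elliptic curve
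$y^2=x(x-1)(x-c)$, and $C$ for the curve of genus $3$ given by
$y^2=\prod_{j=1}^8(x-a_j)$. Let $A$ be the Jacobian of $C$, and set
\[
Z=E_u\times E_v,\qquad E=E_t,\qquad Y=Z\times E,\qquad X=Y\times C.
\]

\begin{thmA}
Let $F$ be an algebraic closure of $\F_p(u,v)$ and $k$ a separable closure of
$F(t,a_1,\dots,a_8)$. For every $N\ge1$ there is a regular homomorphism
$A^3(X_k)\to A(k)^N$ with Zariski dense image. In particular, $A^3(X_k)$ has
no algebraic representative.
\end{thmA}

Call $\phi:A^i(X)\to A'(k)[1/p]$ \emph{$\Z[1/p]$-regular} if for every family
the above map comes from an element of $\Mor(S,A')[1/p]$.

\begin{thmB}
Let $k$ be any algebraically closed field containing
$\F_p(u,v,t,a_1,\dots,a_8)$. For every $N\ge 1$ there is a surjective
$\Z[1/p]$-regular homomorphism $A^3(X_k)\to A(k)^N[1/p]$. In particular,
there is no initial one.
\end{thmB}

By the projective bundle formula, $X\times\P^{d-4}$ gives the same conclusions
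in every dimension $d\ge4$ and every codimension $3\le i\le d-1$.

Our homomorphisms are nonzero on exterior products of a $1$-cycle on $Y$ with
a point of $A$. Such products were studied by Schoen \cite{schoen}, from whom
we take the idea of detecting them on degenerate fibres of the curve. Two
further ideas are borrowed. The non-divisibility of $1$-cycles on threefolds
goes back to Bloch and Esnault \cite{BE}; see also Totaro \cite{totaro}. From
Nori we take the production of independent cycles by conjugation and isogenies
\cite{nori1}, and the infinitesimal argument behind his connectivity theorem
\cite{nori2}, of which Lemma \ref{forms} is an elementary instance.

\subsection*{General assumptions and notations}
\emph{The notation above is kept throughout, and all fields have
characteristic $p>2$. Unless otherwise stated, $\ell$ is a prime different
from $p$ and $H^i$ is $\Q_\ell$-cohomology over an algebraically closed
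field. We put $T=H^1(E_u)\otimes H^1(E_v)\subset H^2(Z)$ and
$V=T\otimes H^1(E)\subset H^3(Y)$. The hyperelliptic involution of $C$ is
$\iota$, and an exponent $-$ denotes its $(-1)$-eigenspace. A subgroup is
saturated if the quotient by it is torsion-free.}

\section*{Outline}

\subsection{Integer-valued functionals}
A $1$-cycle on $Y$ spreads out to a correspondence from $Z$ to an elliptic
surface. In Section \ref{sG} we use its action on $T$ to construct a free
abelian group $G$ of infinite rank and a map $\rho:\CH^2(Y)\to G[1/p]$ which
factors through algebraic equivalence.

\subsection{From codimension $3$ to divisors}
Let $D$ be a curve, $f\in\CH^3(X\times D)$ and $\lambda\in\Hom(G,\Z)$. On a
threefold fibred in the surfaces $C\times D$, the functional
$c\mapsto\lambda\rho(f_*c)$ on $1$-cycles is intersection with a
$\Q$-divisor (Proposition \ref{divisor}). This rests on the vanishing
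theorems of Section \ref{svan}. The divisor defines a map from the Jacobian
of $D$ to $A$, up to isogeny.

\subsection{Denominators}
The singular fibres control the denominators of this map away from $p$, which
gives Theorem B (Section \ref{sreg}). Logarithmic forms control them at $p$,
which gives Theorem A (Section \ref{sp}).

\subsection{Caveat}
Section \ref{sp} uses the imperfection of $k$ in an essential way. We do
\emph{not} decide whether algebraic representatives exist over algebraically
closed fields of characteristic $p$ when $p$ is not inverted. Moreover, our
parameter varieties are smooth and projective. The functorial definition of
\cite{ACMV} allows all smooth ones, which is a different problem over an
imperfect field, and Theorem A makes no claim about it.

\section{Cohomological preliminaries}

\subsection{Logarithmic forms}\label{log}
For $P$ smooth and projective over an algebraically closed field $\Omega$,
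put $\nu^i(P)=H^0(P,W\Omega^i_{\log})$. We need the following facts
\cite{illusie,gros,CR}.

a) $\nu^i(P)$ is a free $\Z_p$-module of finite rank, which spans the slope
$i$ part of $H^i_{\rm crys}(P)\otimes\Q$.

b) Reduction $\omega\mapsto\bar\omega$ embeds $\nu^i(P)/p$ into
$H^0(P,\Omega^i)$.

c) Algebraic correspondences of degree $0$ act on $\nu^i$, compatibly with
products and with their action on crystalline cohomology. A correspondence
whose support does not dominate the target acts by $0$. In particular,
$\nu^i$ is a birational invariant.

d) If $P$ is a curve, the map
$H^0(P,\Omega^1_{\log})\otimes_{\F_p}\Omega\to H^0(P,\Omega^1)$ is injective.
If $P$ is ordinary, the forms $\bar\omega$ span $H^0(P,\Omega^1)$.

By b), pull-back along a generically \'etale dominant map is injective on
$\nu^i$, with saturated image. The same holds for an extension of $\Omega$.

\subsection{Companions}\label{comp}
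Let $U$ be a smooth geometrically connected variety over a finite field
$\F_q$. Let $M$ be a Tate twist of a summand of the cohomology of a smooth
projective $U$-scheme, cut out by an algebraic correspondence. It defines a
pure lisse sheaf $M_\ell$ and, after shrinking $U$, an overconvergent
$F$-isocrystal $M_p$ \cite{ambrosi}. They have the same Frobenius polynomials
\cite{KM}. Correspondences over $U$ induce morphisms of convergent
$F$-isocrystals \cite{morrow}, hence of overconvergent ones \cite{ked1}.

\begin{lemma}\label{companion}
Let $M,M'$ be two such objects of the same weight, with $M_\ell$ absolutely
irreducible. Then $M_p$ is absolutely irreducible. It is a subquotient of
$M'_p$ if and only if $M_\ell$ is a subquotient of $M'_\ell$.
\end{lemma}

\begin{proof}
This is well known. By \cite{weil2} and \cite{ked2}, in either realisation the
order of the pole of $L(U,M^\vee\otimes M')$ at $q^{-\dim U}$ is the dimension
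of the space of morphisms between the semi-simplifications of $M$ and $M'$.
Apply this to $(M,M)$ and to $(M,M')$.
\end{proof}

\subsection{Monodromy}\label{mono}
The cohomology of a variety over an algebraically closed field $\kappa$ is a
representation of $\Gal(\bar K/K)$ for every large enough finitely generated
subfield $K\subset\kappa$. We say that one such representation \emph{occurs}
in another if it is a subquotient of it for large $K$.

The geometric monodromy group of the Legendre family is $SL_2$. That of $C$
is $Sp_6$, even if only $a_1$ varies. Indeed, after sending $a_8$ to infinity,
this is a quadratic twist of the family of \cite[Th.~10.1.16]{KS}. As our
variables are independent, the representations
\[
T,\quad V,\quad T\otimes H^1(C),\quad T\otimes\Sym^2H^1(C),\quad
T\otimes\Lambda^2_0H^1(C)
\]
are absolutely irreducible for every $K$; here $\Lambda^2_0$ is the primitive
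part. Our four curves are ordinary; for $C$, this is because it degenerates
to a union of two rational curves. Hence each of these representations has a
$p$-adic unit among its Frobenius eigenvalues at every closed point of a
suitable model of $K$.

\begin{lemma}\label{unit}
a) Let $P$ be smooth and $P^\circ\subset P$ a dense open subset. Neither $V$
nor $T\otimes H^1(C)$ occurs in $H^1(P)(-1)$ or in the kernel of
$H^3(P)\to H^3(P^\circ)$.\\
b) Neither $T\otimes\Sym^2H^1(C)(1)$ nor $T\otimes\Lambda^2_0H^1(C)(1)$
occurs in the $H^2$ of a smooth projective surface.
\end{lemma}

\begin{proof}
The Frobenius eigenvalues on $H^1(P)$ and on the $H^2$ in b) are algebraic
integers. This gives b) and the first case of a). By purity, the kernel in a)
is a subquotient of $H^1(P')(-1)$, where $P'$ is a smooth dense open subset of
the divisorial part of $P-P^\circ$.
\end{proof}

\begin{lemma}\label{tate}
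Let $\kappa$ be an algebraically closed field containing $a_2,\dots,a_8$, over
which $a_1$ is transcendental. Let $J$ be an abelian variety over a finite
extension $L$ of $\kappa(a_1)$. Then
\[\Hom_L(A,J)\otimes\Q_\ell=\Hom_{\Gal(\bar L/L)}(V_\ell A,V_\ell J).\]
\end{lemma}

\begin{proof}
Call $H$ the right hand side, and descend to a finitely generated field $K$
with $K\kappa=L$. By absolute irreducibility, $V_\ell A\otimes H$ is a
$\Gal(\bar K/K)$-submodule of $V_\ell J$.

Let $\eta$ be an eigenvalue on $H$ of the Frobenius at an ordinary closed
point of a model of $K$. For every eigenvalue $\alpha$ on $V_\ell A$, the
product $\alpha\eta$ is an algebraic integer of the same weight as $\alpha$.
At any given finite place, some $\alpha$ is a unit. So $\eta$ is an algebraic
integer of weight $0$, hence a root of unity. Its order is bounded, since its
degree over $\Q_\ell$ is.

By Chebotarev's theorem, an open subgroup of $\Gal(\bar K/K)$ acts
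unipotently on $H$. By the theorem of Zarhin and Mori \cite[Ch.~XII]{MB},
Tate modules over finitely generated fields are semi-simple and their
homomorphisms are algebraic. So this subgroup acts trivially, and the lemma
follows.
\end{proof}

\section{A free group of $1$-cycles}\label{sG}

In this section, $\Omega$ is an algebraically closed field containing $u,v$,
over which $t$ is transcendental, and $L$ runs through the finite extensions
of $\Omega(t)$ in a fixed algebraic closure.

\subsection{Realisations}
Let $\cE_L\to B_L$ be the relatively minimal elliptic surface over $\Omega$
with generic fibre $E_L$. Let $H_L\subset H^2(\cE_L,\Z_\ell)$ be the
orthogonal complement of $\NS(\cE_L)$. This group is a birational invariant.
It is torsion-free, because $\NS(\cE_L)$ is \cite[Th.~3.1]{shioda}. For
$L\subset L'$, pull-back gives an injection $H_L\to H_{L'}$.

The lattice $T_\ell=H^1(E_u,\Z_\ell)\otimes H^1(E_v,\Z_\ell)$ is orthogonal to
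$\NS(Z)$, since $E_u$ and $E_v$ are not isogenous. Fix a generator $\omega_Z$
of $\nu^2(Z)\simeq\Z_p$.

Given $z\in\CH^2(Y_L)$, choose an extension $\tilde z\in\CH^2(Z\times\cE_L)$
and put
\[
r_\ell(z)=\tilde z_*|_{T_\ell}\in\Hom(T_\ell,H_L),\qquad
r_p(z)=\tilde z_*\omega_Z\in\nu^2(\cE_L).
\]
The first map does land in $H_L$, as $\tilde z^*$ sends divisors to divisors.
A cycle supported over a point of $B_L$ acts on $T_\ell$ through intersection
with divisors of $Z$, hence by $0$, and it kills $\omega_Z$ by
\S\ref{log}~c). So $r_\ell(z)$ and $r_p(z)$ depend only on $z$. They are
compatible with extensions of $L$.

\subsection{Independence of the prime}

\begin{propose}\label{indep}
Let $z_1,\dots,z_m\in\CH^2(Y_L)$. There is a saturated subgroup
$R\subset\Z^m$ with the following properties.\\
a) For every prime $\ell$, including $p$, the kernel of
$(c_i)\mapsto\sum c_ir_\ell(z_i)$ on $\Z_\ell^m$ is $R\otimes\Z_\ell$.\\
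b) For almost all $\ell$, the image of this map is saturated in
$\Hom(T_\ell,H_L)$.\\
c) If $(c_i)\in R$, then $\sum c_i\tilde z_i$ kills the crystalline
realisation of $T$.
\end{propose}

\begin{proof}
Spread out $Z$, $\cE_L$ and the $\tilde z_i$ over a variety $U$ as in
\S\ref{comp}. It dominates the $(u,v)$-plane, in which the union of the curves
$v=u^{p^n}$ is dense. So there is a point $x\in U(\bar\F_p)$ at which $E_u$
and $E_v$ are isogenous. The graph of an isogeny, corrected by fibres, is a
divisor $\delta$ on $Z_x$ whose class is a nonzero element of $T(1)$ in every
realisation. Let $R$ be the kernel of
\[
\sigma:\Z^m\to\NS(\cE_{L,x})/\text{torsion},\qquad
(c_i)\mapsto\sum c_i(\tilde z_{i,x})_*\delta .
\]

A $\Z_\ell$-linear combination of the $\tilde z_i$ defines a morphism of lisse
sheaves on $U$, or of overconvergent $F$-isocrystals if $\ell=p$. Its source
$T$ is irreducible (\S\ref{mono} and Lemma \ref{companion}), so it is either
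zero or injective. Hence it vanishes if and only if it kills $\delta$. For
$\ell=p$, it also vanishes if and only if it kills $\omega_Z$. Since
$\NS\otimes\Q_\ell$ injects into cohomology, we get a) and c).

For almost all $\ell$, the group $\sigma(\Z^m)/\ell$ injects into
$\NS(\cE_{L,x})/\ell$, hence into $H^2(\cE_{L,x},\mu_\ell)$. Evaluating at
$\delta$, we find that $(\Z^m/R)/\ell$ injects into $\Hom(T_\ell,H_L)/\ell$.
This is b).
\end{proof}

\subsection{Saturation}

\begin{lemma}\label{sat}
If $E_L$ is semistable and $L\subset L'$, then $H_L$ is saturated in $H_{L'}$.
\end{lemma}

\begin{proof}
We may enlarge $L'$, so assume that $L'/L$ is normal. Let $n$ be a power of
$\ell$, let $\pi:B_{L'}\to B_L$ be the projection, and let $\cV$ be the first
direct image of $\Z/n$ under $\cE_L\to B_L$. By the Leray spectral sequence,
$H^1(B_L,\cV)$ is the group of classes in $H^2(\cE_L,\Z/n)$ which vanish on
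the fibres and on the zero section. So it contains $H_L/n$.

The map $\cE_{L'}\to\cE_L\times_{B_L}B_{L'}$ only contracts chains of rational
curves to nodes of fibres. Hence the analogue of $\cV$ for $L'$ is $\pi^*\cV$,
and it suffices to prove that $H^1(B_L,\cV)\to H^1(B_{L'},\pi^*\cV)$ is
injective.

The group $\NS(\cE_{L'})$ is torsion-free and
$\Pic^0(\cE_{L'})=\Pic^0(B_{L'})$ \cite[Th.~3.1 and 4.1]{shioda}. Thus
$H^1(\cE_{L'},\Z/n)=H^1(B_{L'},\Z/n)$, and as there is a section, this gives
$H^0(B_{L'},\pi^*\cV)=0$. A $\cV$-torsor which becomes trivial on $B_{L'}$
therefore has a \emph{unique} section there. This section is invariant under
$\operatorname{Aut}(L'/L)$, so it descends to $B_L$.
\end{proof}

\subsection{The group $G$}
By Proposition \ref{indep}, the maps $r_\ell$ and $r_p$ all have the same
kernel on $\varinjlim_L\CH^2(Y_L)[1/p]$. Let $G'$ be the quotient by this
kernel. It is torsion-free. Taking norms, we see that each of its elements
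comes from a separable extension of $\Omega(t)$.

\begin{defn}\label{dG}
Let $G\subset G'$ be the subgroup of those $\gamma$ such that
$r_p(\gamma)\in\nu^2(\cE_L)[1/p]$ lies in $\nu^2(\cE_L)$, where $L$ is a
\emph{separable} extension of $\Omega(t)$ over which $\gamma$ is defined.
\end{defn}

By the end of \S\ref{log}, the choice of $L$ is irrelevant. Clearly
$G[1/p]=G'$.

\begin{thm}\label{free}
a) The map from cycles to $G'$ factors through algebraic equivalence, and $G$
does not depend on $\Omega$.\\
b) $G$ is free abelian of infinite rank.
\end{thm}

\begin{proof}
{\it Step 1: subgroups of finite rank of $G$ are finitely generated.}
Let $\Lambda\subset G$ be spanned by finitely many cycles over a separable $L$
with $E_L$ semistable, and let $\gamma\in G\cap(\Lambda\otimes\Q)$. For
$\ell\ne p$, $r_\ell(\gamma)$ is integral over some $L'$, hence over $L$ by
Lemma \ref{sat}. For $\ell=p$ it is integral by definition. By Proposition
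\ref{indep}, each $r_\ell$ embeds $\Lambda\otimes\Z_\ell$ into a finitely
generated $\Z_\ell$-module, with saturated image for almost all $\ell$. So the
order of $\gamma$ modulo $\Lambda$ is bounded.

{\it Step 2: proof of a).}
By Step 1, $G'$ has no nonzero divisible subgroup. This gives the first
assertion, since algebraically trivial cycles over an algebraically closed
field form a divisible group. Cycles modulo algebraic equivalence do not
change under extensions of algebraically closed fields. Neither do the
vanishing of $r_\ell$ and the integrality of $r_p$. So we may take $\Omega=F$.
Then $G$ is countable, hence free by Step 1 and Pontryagin's criterion
\cite[Th.~19.1]{fuchs}.

{\it Step 3: $G\ne0$.}
The Kummer surface $Z/\pm1$ is birational to
\[w^2=x'(x'-1)(x'-u)\,x(x-1)(x-v).\]
Put $x'=rx$. We get a curve of genus $1$ over $F(r)$, which is a double cover
of the $x$-line branched at $1/r$, $u/r$, $1$, $v$. The cross-ratio of these
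points,
\[\frac{(1-r)(u-rv)}{(1-rv)(u-r)},\]
is not constant; identify it with $t$. Then the curve becomes isomorphic to
$E$ over some $L$, so $\cE_L$ dominates $Z/\pm1$. Pushing forward from $Z$ to
$Z/\pm1$ and pulling back to $\cE_L$ is a correspondence. It is injective on
$T$, because $-1$ acts trivially on $T$.

{\it Step 4: the rank is infinite.}
Suppose that it is finite. Then the absolute Galois group of $F(t)$ acts on
$G\otimes\Q$ through a faithful action of some finite quotient
$\Gal(L_0/F(t))$.

Let $\theta$ be an automorphism of $\bar{F(t)}$ which fixes $t$ and is the
$p$-th power on $F$. It carries $Y$ to $Z^{(p)}\times E$. Followed by
pull-back along the Frobenius isogeny $Z\to Z^{(p)}$, it induces an
automorphism $\Phi$ of $G\otimes\Q$ such that
$\Phi\tau=(\theta\tau\theta^{-1})\Phi$ for all $\tau$ in the Galois group.
Hence $\theta(L_0)=L_0$.

A coherent sheaf on $\P^1_F$ with an isomorphism to its $\theta$-conjugate
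descends canonically to $\P^1_{\F_p}$ \cite[Prop.~1.1]{drinfeld}. So the cover
$B_{L_0}\to\P^1$ descends to $\F_p$, and so does $\cE_{L_0}$. Taking norms,
every element of $G\otimes\Q$ comes from $L_0$. By Step 3, $T$ then occurs in
the cohomology of a surface defined over $\F_p$. This contradicts
\S\ref{mono}.
\end{proof}

For any algebraically closed field $k$ containing $u,v,t$, we thus get a map
\[\rho:\CH^2(Y_k)\to G[1/p]\]
which factors through algebraic equivalence and is compatible with field
embeddings over $k$. Its values on cycles defined over the separable closure
of $F(t)$ span $G\otimes\Q$.

\section{Vanishing theorems for the curve $C$}\label{svan}

\subsection{Differential forms}

\begin{lemma}\label{forms}
Let $M/\kappa$ be a field extension such that $a_1,\dots,a_8\in M$ have
linearly independent differentials in $\Omega^1_{M/\kappa}$. Then
$H^0(C_M,\Omega^i_{C_M/\kappa})^-=0$ for $i\le3$.
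\end{lemma}

\begin{proof}
Write an anti-invariant form as $(dx\wedge P+Q)/y$, with
$P\in M(x)\otimes\Omega^{i-1}_{M/\kappa}$ and
$Q\in M(x)\otimes\Omega^i_{M/\kappa}$. At the point $x=a_j$, a basis of the
$1$-forms is given by $d(x-a_j)/y$ and a basis of $\Omega^1_{M/\kappa}$. So
regularity at finite distance means that $P$ and $Q$ are polynomials and that
\[Q(a_j)=-da_j\wedge P(a_j)\qquad(1\le j\le8).\]
Regularity at infinity gives $\deg P\le2$ and $\deg Q\le4$.

Complete the $da_j$ to a basis of $\Omega^1_{M/\kappa}$ and expand $Q$ in
exterior monomials. The coefficient of a monomial vanishes at $a_j$ whenever
$da_j$ is not one of its factors. It therefore has at least $5$ roots, so
$Q=0$. Now $da_j\wedge P(a_j)=0$ for all $j$, and the same argument gives
$P=0$.
\end{proof}

\subsection{Absence of $V$}
Let $\Conf$ be the variety of $8$-tuples of distinct points of the affine
line. We view $C$ as a family of curves over it.

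\begin{propose}\label{noV}
Let $\kappa$ be an algebraically closed field containing $u,v,t$, and let $W$
be a smooth connected $\kappa$-variety with a dominant morphism to
$\Conf_\kappa$. Then $V$ does not occur in $H^3(C_W)^-$.
\end{propose}

\begin{proof}
By Lemma \ref{unit}~a) we may shrink $W$. We may also replace it by a finite
\'etale cover, or change it by a universal homeomorphism. So we may assume that
$W\to\Conf$ is smooth. By \cite[2.24 and Th.~4.1]{dJ}, we may further assume
that $W$ is the complement of a normal crossing divisor in a smooth projective
variety over which $C_W$ extends to a stable curve. The total space of this
curve is log regular. By \cite{niziol}, $C_W$ then has a smooth projective
compactification $P$. Let $\Gamma\subset P\times P$ be the closure of the
graph of $\iota$.

Suppose that $V$ occurs. Spread out, and specialise to a sufficiently general
closed point, with residue field $\F_q$. Then Frobenius has an eigenvalue
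$\alpha$ of weight $3$ on $H^3(C_W)^-$ which is a $p$-adic unit. The part of
weight $3$ of $H^3(C_W)$ is a quotient of $H^3(P)$. Hence $(\alpha,-1)$ is a
joint eigenvalue of Frobenius and $\Gamma$ on $H^3(P)$.

The traces on $H^3(P)$ of the monomials in these two commuting operators are
rational, and are the same in crystalline cohomology \cite{KM}. So the complex
conjugate $(q^3/\alpha,-1)$ is a joint eigenvalue on $H^3_{\rm crys}(P)$. It
has slope $3$, so $\nu^3(P_{\bar\F_q})^-\ne0$. By \S\ref{log}~b), there is a
nonzero anti-invariant $3$-form on $P_{\bar\F_q}$. This contradicts Lemma
\ref{forms}.
\end{proof}

\subsection{A variant}
The next result will only be used in Section \ref{sp}.

\begin{propose}\label{noM}
Let $\Omega$ be the algebraic closure of $F(a_1,\dots,a_8)$, and let
$L/\Omega(t)$ be finite and separable. Let $J'$ be an abelian variety over $L$
with $\Hom_{\bar L}(A,J')=0$. Let $B^\circ\subset B_L$ be a dense affine open
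subset over which $E$ and $J'$ have good reduction. Then $T\otimes H^1(C)$
does not occur in
\[H=H^1(B^\circ,H^1(E)\otimes H^1(J')).\]
\end{propose}

\begin{proof}
Spread out $B^\circ$ to a family of curves $\pi:\Sigma\to U$, where $U$ is a
small enough smooth $F$-variety, generically finite over $\Conf$. On $\Sigma$,
consider the semi-simple lisse sheaf
\[\cF=H^1(E)\otimes H^1(J')\otimes H^1(C)^\vee .\]

Suppose that $T\otimes H^1(C)$ occurs in $H$. It then occurs in the part of
lowest weight $3$, on which $\pi_1(U)$ acts semi-simply \cite[3.4.1]{weil2}.
Hence $T$ occurs in $H^0(U,R^1\pi_*\cF)$.

The map $H^1(\Sigma,\cF)\to H^0(U,R^1\pi_*\cF)$ is onto. Indeed,
$\pi^*\pi_*\cF$ is a direct summand of $\cF$, and $\pi$ has a finite \'etale
multisection, so that $H^2(U,\pi_*\cF)$ injects into $H^2(\Sigma,\cF)$. Thus
$T$ occurs in $I=H^1(\Sigma,\cF)$. This remains true if we shrink $\Sigma$.

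Now fibre $\Sigma$ over the $t$-line. Let $\Sigma'$ be a component of the
geometric generic fibre; we may assume it smooth. It is a variety over
$\bar{F(t)}$, generically finite over $\Conf$. The image of $\pi_1(\Sigma')$
in $\pi_1(\Sigma)$ is normal, and $H^0(\Sigma',\cF)=0$ by Lemma \ref{tate}. By
inflation and restriction, $I$ injects into
\[
H^1(\Sigma',\cF)=\Hom(H^1(E),H'),\qquad
H'=H^1(\Sigma',H^1(J')\otimes H^1(C)).
\]
Its image is fixed by an open subgroup of $\Gal(\bar{F(t)}/F(t))$, which acts
absolutely irreducibly on $H^1(E)$. So $I\otimes H^1(E)$ injects into $H'$,
and $V$ occurs in $H'$. But $H'$ is a summand of $H^3(C_W)^-$, where $W$ is
the total space of $J'$ over $\Sigma'$. This contradicts Proposition
\ref{noV}.
\end{proof}

\section{Regular homomorphisms after inverting $p$}\label{sreg}

In this section $k$ is as in Theorem B. Choose an algebraically closed
subfield $\kappa\subset k$, containing $u,v,t,a_2,\dots,a_8$, such that $a_1$
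is a transcendence basis of $k/\kappa$. Fix $\lambda\in\Hom(G,\Z)$, and denote
again by $\lambda$ the composition $\lambda\rho:\CH^2(Y_k)\to\Z[1/p]$.

\subsection{The homomorphism attached to a family}\label{hf}
Let $D$ be a smooth connected projective curve over $k$, with Jacobian $J$.
The divisorial correspondence $\Gamma_g$ inducing $g\in\Hom(J,A)$ may be
chosen orthogonal to the fibres of both projections. This identifies
$\Hom(J,A)$ with the orthogonal complement of these fibres in
$\NS(C\times D)$, on which the intersection form is nondegenerate.

A cycle $f\in\CH^3(Y\times C\times D)$ defines a map $b\mapsto f(b)$ from
$J(k)$ to $A^3(X_k)$. It also defines a map
$f_*:\CH_1(C\times D)\to\CH^2(Y_k)$.

\begin{defn}
Let $h_f\in\Hom(J,A)\otimes G\otimes\Q$ be the element such that
\[\Gamma_{h_f}\cdot\Gamma_g=\rho(f_*\Gamma_g)\quad\text{for all }g\in\Hom(J,A).\]
Let $h_f^\lambda\in\Hom(J,A)\otimes\Q$ be its image under $\lambda$.
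\end{defn}

This is additive in $f$. If $\pi$ is a correspondence from a curve $D'$ to
$D$, and if $\gamma\in\CH^2(Y_k)$, the projection formula gives
\begin{equation}\label{funct}
h_{\pi^*f}=h_f\circ\pi_*,\qquad
h_{\gamma\times\Gamma_g}=g\otimes\rho(\gamma).
\end{equation}

\subsection{A divisor on a threefold}\label{model}
Choose a finite extension $L$ of $\kappa(a_1)$ over which $D$, $f$ and the
elements of $\Hom(J,A)$ are defined. Let $B$ be its smooth projective curve
over $\kappa$. Enlarging $L$, we may assume that $C_L$ and $D_L$ have rational
points, and regular semistable models $\cC,\cD$ over $B$ whose fibres have
smooth components.

The singularities of $\cC\times_B\cD$ are ordinary double points $xy=zw$, one
for each pair of nodes over the same point of $B$. Blowing them up, we get a
smooth projective threefold $\cW$, with projections $p_1$ to $\cC$ and $p_2$
to $\cD$. A section of $\cD$ avoids the nodes, so it embeds $\cC$ into $\cW$,
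and symmetrically. Extend $f$ to an element of $\CH^3(Y\times\cW)$, still
denoted by $f$.

\begin{propose}\label{divisor}
There is a $\Q$-divisor $\Theta$ on $\cW$ such that
$\Theta\cdot c=\lambda(f_*c)$ for every $1$-cycle $c$ on $\cW$.
\end{propose}

\begin{proof}
We must show that $\rho(f_*c)=0$ if $c$ is numerically trivial. Let an
exponent $\circ$ denote restriction to a small affine open subset $B^\circ$ of
$B$. We omit Tate twists in Steps 2 and 3.

{\it Step 1: $f^*:V\to H^3(\cW)$ is zero.}
Choose an algebraically closed $\kappa_1\subset\kappa$, containing $u,v,t$,
such that $a_2,\dots,a_8$ is a transcendence basis of $\kappa/\kappa_1$.
Spread out $\cD^\circ$ and $f$ over $\kappa_1$. We get a smooth
$\kappa_1$-variety $W$ dominating $\Conf$, and $V\to H^3(\cW^\circ)$ factors
through $H^3(C_W)$. By Proposition \ref{noV}, its anti-invariant component is
zero. The invariant part of $H^3(\cW^\circ)$ is
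\[H^3(\P^1\times\cD^\circ)=H^1(B^\circ)(-1)\oplus H^1(\cD^\circ)(-1).\]
By Lemma \ref{unit}~a), $V$ occurs neither there nor in the kernel of
$H^3(\cW)\to H^3(\cW^\circ)$.

{\it Step 2: $\rho(f_*c)=0$ if $c$ is homologically trivial.}
Write $\kappa=\bar{\Omega(t)}$ as in Section \ref{sG}. Then $\cW$, $f$ and $c$
spread out over an affine open subset $B'$ of $B_{L'}$, for some finite
$L'/\Omega(t)$. Let $w:\cW'\to B'$ and $e:\cE'\to B'$ be the resulting smooth
families, with generic fibres $\cW$ and $E$. For $\alpha\in T$, the
restriction of $r_\ell(f_*c)(\alpha)$ to $\cE'$ is the direct image of
\[f_*\alpha\cup[c]\in H^8(\cE'\times_{B'}\cW').\]
By assumption $[c]\in H^1(B',R^3w_*\Q_\ell)$. So this direct image is obtained
by applying to $[c]$ the morphism $R^3w_*\Q_\ell\to R^1e_*\Q_\ell$ that
$f_*\alpha$ defines on the fibres. The transpose of this morphism is
$\beta\mapsto\pm f^*(\alpha\otimes\beta)$, which is zero by Step 1. Therefore
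$r_\ell(f_*c)(\alpha)$ is a combination of classes of vertical curves. It is
also orthogonal to all curves, so it is zero.

{\it Step 3: a numerically trivial $c$ is homologically trivial.}
Let $\xi\in H^2(\cW)$. By Lemma \ref{tate}, after subtracting a combination of
divisor classes, $\xi$ vanishes on the geometric generic fibre. On $\cW^\circ$
it then lies in $H^1(B^\circ,H^1(C)\oplus H^1(D))$. So it agrees there with
$p_1^*\xi_1+p_2^*\xi_2$, where $\xi_1$ and $\xi_2$ are its restrictions to
embedded copies of $\cC$ and $\cD$. The difference is a combination of
vertical divisors.

Thus $H^2(\cW)$ is spanned by divisor classes, $p_1^*H^2(\cC)$ and
$p_2^*H^2(\cD)$. Finally, the $p_{i*}c$ are numerically trivial divisors on
surfaces, so they are homologically trivial.
\end{proof}

\subsection{The key lemma}

\begin{lemma}\label{key}
Let $n\ge1$ be such that $g=nh_f^\lambda$ lies in $\Hom(J,A)$. If $b\in J(k)$
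and $nf(b)=0$, then $2g(b)$ is killed by a power of $p$.
\end{lemma}

\begin{proof}
Take $L$ in \S\ref{model} so large that $b$ is the class of a divisor
$\sum n_\mu x_\mu$ of degree $0$ with $x_\mu\in D(L)$, and that $nf(b)=0$
holds over $L$. For a $\Q$-divisor class $\Xi$ on $\cW$, let $\Xi_b$ be the
combination, with coefficients $n_\mu$, of its restrictions to the copies of
$\cC$ defined by the $x_\mu$. Define $f_b\in\CH^3(Y\times\cC)$ in the same
way. Let $\mathcal N\subset\NS(\cC)\otimes\Q$ be the subgroup generated by the
rational multiples of a fibre and the vertical divisors with coefficients in
$\Z[1/p]$.

{\it Step 1: $n\Theta_b\in\mathcal N$.}
We have $\Theta_b\cdot c=\lambda(f_{b*}c)$ for every curve $c$ on $\cC$. By
localisation, $nf_b$ is a sum of direct images of cycles
$w_i\in\CH^2(Y\times C_i)$, where the $C_i$ are components of fibres. Choose a
point $y_i\in C_i$. As $\lambda$ factors through algebraic equivalence,
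\[n\Theta_b\cdot c=\sum_i\lambda(w_{i*}y_i)\,(C_i\cdot c).\]
So $n\Theta_b$ is numerically equivalent to $\sum\lambda(w_{i*}y_i)C_i$.

{\it Step 2: removing denominators.}
A curve on the generic fibre of $\cW\to B$ is algebraically equivalent, on
$\cW_k$, to its specialisations. So the component of $\Theta$ in the last
summand of
\[
\Pic(C_L\times D_L)_\Q=\Pic(C_L)_\Q\oplus\Pic(D_L)_\Q\oplus\Hom(J,A)_\Q
\]
is $h_f^\lambda$. Hence there is an \emph{integral} divisor $\Xi$ on $\cW$,
inducing $g$, such that
\[n\Theta\sim_\Q\Xi+p_1^*\Theta_1+p_2^*\Theta_2+\Upsilon\]
with $\Theta_1,\Theta_2,\Upsilon$ some $\Q$-divisors and $\Upsilon$ vertical.

Fix a point of $B$, and let $C_i$ and $D_j$ be the components of the fibres of
$\cC$ and $\cD$ over it. Let $m_{ij}$ be the coefficient in $\Upsilon$ of the
strict transform of $C_i\times D_j$. Consider the exceptional quadric over a
pair of nodes in $C_i\cap C_{i'}$ and $D_j\cap D_{j'}$, and let $\delta$ be
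the difference of two lines from its two rulings. Then $\delta$ has degree $0$
on the exceptional divisors and on pull-backs from $\cC$ and $\cD$. The strict
transforms indexed by $(i,j)$ and $(i',j')$ cut the quadric along lines of one
ruling, and the two others along lines of the other ruling. Thus
\[
m_{ij}-m_{i'j}-m_{ij'}+m_{i'j'}=\pm\Upsilon\cdot\delta
=\pm(n\lambda(f_*\delta)-\Xi\cdot\delta)\in\Z[1/p].
\]

As both fibres are connected, we may write $m_{ij}\equiv m_i+m'_j$ modulo
$\Z[1/p]$. Since $\sum n_\mu=0$, the $m_i$ contribute nothing to $\Upsilon_b$,
while the $m'_j$ contribute a multiple of the fibre. So
$\Upsilon_b\in\mathcal N$. Moreover $(p_1^*\Theta_1)_b=0$, and
$(p_2^*\Theta_2)_b$ comes from $B$. With Step 1, we get $\Xi_b\in\mathcal N$.

{\it Step 3: conclusion.}
The integral divisor $\Xi_b$ extends $g(b)\in\Pic^0(C_L)$. By Step 2, some
$p^eg(b)$ extends to a divisor on $\cC$ which is numerically a rational
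multiple of a fibre. Since $A$ has no constant factor, $\Pic^0(\cC)_{\rm red}$
maps to $0$ in $A$; hence $g(b)$ is torsion. Also, $p^eg(b)$ lies in the
identity component of the N\'eron model at every point of $B$ \cite[9.5]{BLR}.
So the same is true of the prime-to-$p$ part $y$ of $g(b)$.

At the finite places of $\kappa(a_1)$, the curve $C$ is smooth or nodal, so
this identity component commutes with base change. Hence $y$ is unramified at
these places. At infinity, $C$ is a ramified quadratic twist of the curve
$y^2=(1-x/a_1)\prod_{j\ge2}(x-a_j)$, which has good reduction. So inertia acts
there through $\pm1$, nontrivially. The affine line has no nontrivial tame
\'etale cover. Therefore $y$ is rational over $\kappa(a_1)$, and $y=-y$.
\end{proof}

\subsection{Proof of Theorem B}

\begin{thm}\label{reg}
We have $2h_f^\lambda\in\Hom(J,A)[1/p]$ for all $(D,f)$. There is a unique
homomorphism $\phi_\lambda:A^3(X_k)\to A(k)[1/p]$ such that
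\begin{equation}\label{formula}
\phi_\lambda(f(b))=2h_f^\lambda(b)
\end{equation}
for all $(D,f)$ and all $b\in J(k)$. It is $\Z[1/p]$-regular.
\end{thm}

\begin{proof}
Let $n,g$ be as in Lemma \ref{key}, and let $n'$ be the prime-to-$p$ part of
$n$. By this lemma, $2g$ kills $J[n']$. This proves the first claim.

The classes $f(b)$ generate $A^3(X_k)$. Suppose that $\sum f_i(b_i)=0$, for
curves $D_i$ with Jacobians $J_i$. Take a smooth curve $D\subset\prod D_i$
whose Jacobian maps onto $\prod J_i$, and lift $(b_i)$ to a point $b$. Let $f$
be the sum of the pull-backs of the $f_i$. Then $f(b)=0$. By \eqref{funct},
$2h_f^\lambda(b)=\sum 2h_{f_i}^\lambda(b_i)$. With $n,g$ as before, write
$b=nb'$. Then $nf(b')=0$, so $2h_f^\lambda(b)=2g(b')=0$ in $A(k)[1/p]$ by
Lemma \ref{key}. Hence $\phi_\lambda$ is well defined.

Formula \eqref{formula} does not involve $\kappa$. It shows that
$\phi_\lambda$ commutes with embeddings between algebraically closed
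extensions of $k$. Let $(S,s_0,\zeta)$ be a family, $k'$ an algebraic closure
of $k(S)$ and $\eta\in S(k')$ the generic point. Then
$\phi_\lambda(\zeta_\eta-\zeta_{s_0})$ is fixed by
$\operatorname{Aut}(k'/k(S))$, so it is an element $\psi$ of
$A(k(S))[1/p]=\Mor(S,A)[1/p]$. The equality
\[\phi_\lambda(\zeta_s-\zeta_{s_0})=\psi(s)\]
then holds for every geometric point $s$ over the generic point of $S$.

For $s\in S(k)$, take a smooth projective curve $D$ over $k'$ with a map to
$S$ whose image contains $\eta$, $s$ and $s_0$. On $D$, both sides are given
by elements of $\Mor(D,A)[1/p]$. They agree at the generic point of $D$, hence
at $s$.
\end{proof}

Given $N$, Theorem \ref{free} provides cycles $\gamma_1,\dots,\gamma_N$ on
$Y$, defined over the separable closure of $F(t)$, and
$\lambda_1,\dots,\lambda_N\in\Hom(G,\Z)$ with
$\det(\lambda_i(\gamma_j))\neq0$. The $\rho(\gamma_j)$ lie in $G$, so this
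matrix has integer entries. By \eqref{funct} and \eqref{formula}, the
composition
\begin{equation}\label{isog}
A(k)^N\xrightarrow{(b_j)\mapsto\sum\gamma_j\times b_j}A^3(X_k)
\xrightarrow{(\phi_{\lambda_i})}A(k)^N[1/p]
\end{equation}
is induced by the isogeny with matrix $(2\lambda_i(\gamma_j))$. This proves
Theorem B.\qed

\section{Integrality at $p$}\label{sp}

From now on $k$ is as in Theorem A, and $\Omega\subset\bar k$ is the algebraic
closure of $F(a_1,\dots,a_8)$. Thus $k$ lies in the separable closure of
$\Omega(t)$, and Lemma \ref{forms} applies to $k/F$.

\subsection{Two consequences of imperfection}

\begin{lemma}\label{KS}
a) $A(k)$ has no $p$-torsion.\\
b) Let $g:J\to A$ be a homomorphism of abelian varieties over $k$. If $g^*$
kills $H^0(A,\Omega^1_{A/k})$, then $g$ is divisible by $p$.
\end{lemma}

\begin{proof}
Regular $1$-forms on $C_k/k$ are anti-invariant. So by Lemma \ref{forms}, no
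nonzero one lifts to $H^0(C_k,\Omega^1_{C_k/F})$.

a) A point killed by $p$ is the class of a divisor $\Delta$ with
$p\Delta=\operatorname{div}(\psi)$, $\psi\in k(C)$. The form $d\psi/\psi$ is a
regular section of $\Omega^1_{C_k/F}$, so it vanishes in $\Omega^1_{C_k/k}$.
Hence $\psi$ is a $p$-th power in $\bar k(C)$, and $\Delta$ is principal.

b) The kernel of $g^*$ on $H^1_{\rm dR}(A/k)=H^1_{\rm dR}(C_k/k)$ is stable
under the Gauss--Manin connection and contains $H^0(\Omega^1_{C_k/k})$. Its
orthogonal complement is then stable and contained in
$H^0(\Omega^1_{C_k/k})$. So this complement is killed by the Kodaira--Spencer
map, which is the obstruction to lifting to $\Omega^1_{C_k/F}$. It is
therefore zero, and $g^*=0$ on $H^1_{\rm dR}$. Over $\bar k$, the latter is
the Dieudonn\'e module of the $p$-torsion \cite{oda}. So $g$ kills $J[p]$.
\end{proof}

\subsection{The action of a family on $3$-forms}
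Let $D$ be a smooth connected projective curve over $k$, with Jacobian $J$,
and let $f\in\CH^3(X\times D)$. Let $(g_j)$ be a basis of $\Hom(J,A)$; this
group is the same over $k$ and $\bar k$. Write
\[h_f=\sum g_j\otimes\gamma_j,\qquad\gamma_j\in G\otimes\Q.\]

All these data are defined over a finite \emph{separable} extension $L$ of
$\Omega(t)$, over which we may assume that $E$ and $D$ are semistable. As in
\S\ref{model}, let $\cD$ and $\cY$ be smooth projective models over $\Omega$
of $D_L$ and $E\times_LD$. An extension of $f$ to $Z\times C\times\cY$ is a
correspondence from $Z\times C$ to $\cY$. By \S\ref{log}~c), the element
\[
c_f(\omega)=f_*(\omega_Z\wedge\omega)\in\nu^3(\cY),\qquad\omega\in\nu^1(C),
\]
does not depend on the extension. Similarly, an extension of $\Gamma_{g_j}$
sends $\omega$ to an element $\omega_j\in\nu^1(\cD)$. The restriction of
$\bar\omega_j$ to $D$ is $g_j^*\bar\omega$, up to a sign which depends only on
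conventions and which we ignore.

\begin{propose}\label{threeform}
We have $c_f(\omega)=\sum r_p(\gamma_j)\wedge\omega_j$ in
$\nu^3(\cY)\otimes\Q$.
\end{propose}

\begin{proof}
We use rational coefficients. The formula is clear for
$f=\gamma\times\Gamma_{g_j}$. Subtracting such cycles, we may assume $h_f=0$,
and must show that $c_f=0$.

Write the identity of $J$ as a sum of endomorphisms which factor through $A$
and of an idempotent $e$ whose image $J'$ satisfies $\Hom(A,J')=0$. This
decomposes $f$, up to cycles which are pulled back from $X$ or supported over
points of $D$. These cycles have $c_f=0$: the former because
$\nu^3(\cE_L)=0$, the latter by \S\ref{log}~c). In view of \eqref{funct}, two
cases remain.

{\it Case 1: $D=C$ and $h_f=0$.}
Take $\cY=\cE_L\times C$. In crystalline cohomology, the slope $3$ part of
$H^3(\cY)$ lies in $H^2(\cE_L)\otimes H^1(C)$. So it suffices to show that the
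map
\[T\otimes H^1(C)\otimes H^1(C)(1)\to H^2(\cE_L)\]
defined by $f$ has zero crystalline realisation. Its source is the direct sum
of $T$ and of the two objects of Lemma \ref{unit}~b). It vanishes on the
latter by that lemma and Lemma \ref{companion}. On $T$ it is the action of the
cycle $f_*\Gamma_{\rm id}$. We have $\rho(f_*\Gamma_{\rm id})=0$, so it
vanishes there by Proposition \ref{indep}~c).

{\it Case 2: $f$ is fixed by $e$.}
Let $\Pi$ be the closure in $\cY\times\cY$ of a cycle representing the
correspondence ${\rm id}_E\times e$ over $L$. It fixes $c_f(\omega)$. Its
characteristic polynomial on $H^3(\cY)$ has rational coefficients and does not
depend on the realisation \cite{KM}. So its generalised eigenspace $M'$ for
the eigenvalue $1$ is cut out by a polynomial in $\Pi$.

Suppose that $c_f\ne0$. Then $f$ induces a nonzero map
$T\otimes H^1(C)\to M'$ in crystalline cohomology. By Lemma \ref{companion},
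$T\otimes H^1(C)$ occurs in $M'_\ell$. Restrict to the inverse image
$\cY^\circ$ of a small affine open subset $B^\circ\subset B_L$. By the Leray
spectral sequence, $H^3(\cY^\circ)$ is built from subquotients of
$H^1(\cY^\circ)(-1)$ and from $H^1(B^\circ,H^1(E)\otimes H^1(D))$, on which
$\Pi$ acts through $e$. By Lemma \ref{unit}~a), $T\otimes H^1(C)$ therefore
occurs in $H^1(B^\circ,H^1(E)\otimes H^1(J'))$. This contradicts Proposition
\ref{noM}.
\end{proof}

\begin{propose}\label{integral}
For every $\lambda\in\Hom(G,\Z)$, we have $2h_f^\lambda\in\Hom(J,A)$.
\end{propose}

\begin{proof}
By Theorem \ref{reg} it suffices to show that
$\gamma_j\in G\otimes\Z_{(p)}$ for all $j$. As $L$ is separable over
$\Omega(t)$, this means that $r_p(\gamma_j)\in\nu^2(\cE_L)$ (Definition
\ref{dG}).

Let $m\ge0$ be minimal such that all the $\theta_j=p^mr_p(\gamma_j)$ are
integral, and suppose that $m>0$. Write
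$\bar\theta_j=\psi_j\,dt\wedge\omega_E$, where $\omega_E$ is a nonzero
invariant form on $E$ and $\psi_j\in L$. By \S\ref{log}~b), the $\psi_j$ are
not all zero. Since $c_f(\omega)$ is integral, Proposition \ref{threeform}
gives $\sum\bar\theta_j\wedge\bar\omega_j=0$. In other words,
\[
\sum\psi_j\,g_j^*\bar\omega=0\quad\text{in }H^0(D_{\bar k},\Omega^1)
\quad\text{for all }\omega\in\nu^1(C).
\]

The forms $g_j^*\bar\omega$ are logarithmic. By \S\ref{log}~d), the relation
persists if we apply to the $\psi_j$ any $\F_p$-linear form
$\varepsilon:\bar k\to\F_p$. Choose $\varepsilon$ which does not kill all of
them, and lift $\varepsilon(\psi_j)$ to $n_j\in\Z$. Then $g=\sum n_jg_j$ is
not divisible by $p$. But $g^*$ kills all the $\bar\omega$, which span the
regular $1$-forms as $C$ is ordinary. This contradicts Lemma \ref{KS}~b).
\end{proof}

\subsection{Proof of Theorem A}
By Bertini's theorem, two rational points of a smooth connected projective
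$k$-variety of positive dimension lie on a smooth connected curve. So
$A^3(X_k)$ is generated by classes $f(b)$ with $D$, $f$ and $b$ defined over
$k$. By Lemma \ref{KS}~a), $A(k)$ injects into $A(\bar k)[1/p]$. By
Proposition \ref{integral} and \eqref{formula}, $\phi_\lambda$ therefore
induces a homomorphism
\[\phi_\lambda:A^3(X_k)\to A(k).\]

Let us show that it is regular. Let $(S,s_0,\zeta)$ be a family with
$\dim S>0$. By Theorem \ref{reg}, the map
$s\mapsto\phi_\lambda(\zeta_s-\zeta_{s_0})$ is given by some
$\psi\in\Hom(\Alb S,A)[1/p]$.

Cut $S$ by successive smooth hypersurface sections of large degree through
$s_0$, until we reach a curve $D$, with Jacobian $J$. By Serre vanishing,
restriction to $D$ is injective on $H^1(\mathcal O)$ and on $H^0(\Omega^1)$.
By the Lefschetz theorem, it is injective on the prime-to-$p$ torsion of
$\Pic$. So $\Pic^0(S)_{\rm red}\to J$ is injective on Lie algebras and on all
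torsion points, hence is a closed immersion. Dually, $J\to\Alb S$ is onto and
its kernel is an abelian variety.

By Proposition \ref{integral}, the pull-back of $\psi$ to $J$ is a
homomorphism. A multiple of it kills this kernel, so it does too. Hence
$\psi\in\Hom(\Alb S,A)$, and $\phi_\lambda$ is regular.

Finally, the cycles $\gamma_j$ of \eqref{isog} are defined over $k$. So the
image of $(\phi_{\lambda_1},\dots,\phi_{\lambda_N})$ contains the image of
$A(k)^N$ under an isogeny, and is Zariski dense. An algebraic representative
would thus have dimension at least $3N$ for every $N$, which is
impossible.\qed

\begin{thebibliography}{99}

\bibitem{ACMV} J. Achter, S. Casalaina-Martin, C. Vial, \emph{A functorial
approach to regular homomorphisms}, Algebr. Geom. 10 (2023).

\bibitem{ambrosi} E. Ambrosi, \emph{Specialization of N\'eron--Severi groups in
positive characteristic}, Ann. Sci. \'Ec. Norm. Sup. 56 (2023).

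\bibitem{BE} S. Bloch, H. Esnault, \emph{The coniveau filtration and
non-divisibility for algebraic cycles}, Math. Ann. 304 (1996).

\bibitem{BLR} S. Bosch, W. L\"utkebohmert, M. Raynaud, \emph{N\'eron models},
Springer, 1990.

\bibitem{CR} A. Chatzistamatiou, K. R\"ulling, \emph{Hodge--Witt cohomology and
Witt-rational singularities}, Doc. Math. 17 (2012).

\bibitem{CH} Y. Chen, W. Hu, \emph{Hausdorff Chow groups, adequate
equivalence, and Abel--Jacobi kernels}, arXiv:2612.37112.

\bibitem{weil2} P. Deligne, \emph{La conjecture de Weil, II}, Publ. Math.
IH\'ES 52 (1980).

\bibitem{drinfeld} V. Drinfeld, \emph{Varieties of modules of $F$-sheaves},
Funct. Anal. Appl. 21 (1987).

\bibitem{fuchs} L. Fuchs, \emph{Infinite abelian groups, I}, Academic Press,
1970.

\bibitem{gros} M. Gros, \emph{Classes de Chern et classes de cycles en
cohomologie de Hodge--Witt logarithmique}, M\'em. Soc. Math. France 21 (1985).

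\bibitem{illusie} L. Illusie, \emph{Complexe de de Rham--Witt et cohomologie
cristalline}, Ann. Sci. \'Ec. Norm. Sup. 12 (1979).

\bibitem{dJ} A. J. de Jong, \emph{Smoothness, semi-stability and alterations},
Publ. Math. IH\'ES 83 (1996).

\bibitem{kahn} B. Kahn, \emph{On the universal regular homomorphism in
codimension $2$}, Ann. Inst. Fourier 71 (2021).

\bibitem{KM} N. Katz, W. Messing, \emph{Some consequences of the Riemann
hypothesis for varieties over finite fields}, Invent. Math. 23 (1974).

\bibitem{KS} N. Katz, P. Sarnak, \emph{Random matrices, Frobenius eigenvalues,
and monodromy}, Amer. Math. Soc., 1999.

\bibitem{ked1} K. Kedlaya, \emph{Full faithfulness for overconvergent
$F$-isocrystals}, in Geometric aspects of Dwork theory, de Gruyter, 2004.

\bibitem{ked2} K. Kedlaya, \emph{Fourier transforms and $p$-adic ``Weil II''},
Compos. Math. 142 (2006).

\bibitem{MB} L. Moret-Bailly, \emph{Pinceaux de vari\'et\'es ab\'eliennes},
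Ast\'erisque 129 (1985).

\bibitem{morrow} M. Morrow, \emph{A variational Tate conjecture in crystalline
cohomology}, J. Eur. Math. Soc. 21 (2019).

\bibitem{murre} J. P. Murre, \emph{Applications of algebraic $K$-theory to the
theory of algebraic cycles}, in Lect. Notes in Math. 1124, Springer, 1985.

\bibitem{niziol} W. Nizio\l, \emph{Toric singularities: log-blow-ups and global
resolutions}, J. Algebraic Geom. 15 (2006).

\bibitem{nori1} M. Nori, \emph{Cycles on the generic abelian threefold}, Proc.
Indian Acad. Sci. 99 (1989).

\bibitem{nori2} M. Nori, \emph{Algebraic cycles and Hodge theoretic
connectivity}, Invent. Math. 111 (1993).

\bibitem{oda} T. Oda, \emph{The first de Rham cohomology group and Dieudonn\'e
modules}, Ann. Sci. \'Ec. Norm. Sup. 2 (1969).

\bibitem{OS} J. C. Ottem, F. Suzuki, \emph{A pencil of Enriques surfaces with
non-algebraic integral Hodge classes}, Math. Ann. 377 (2020).

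\bibitem{saito} H. Saito, \emph{Abelian varieties attached to cycles of
intermediate dimension}, Nagoya Math. J. 75 (1979).

\bibitem{samuel} P. Samuel, \emph{Relations d'\'equivalence en g\'eom\'etrie
alg\'ebrique}, Proc. ICM (Edinburgh, 1958).

\bibitem{schoen} C. Schoen, \emph{On certain exterior product maps of Chow
groups}, Math. Res. Lett. 7 (2000).

\bibitem{shioda} T. Shioda, \emph{On the Mordell--Weil lattices}, Comment.
Math. Univ. St. Pauli 39 (1990).

\bibitem{totaro} B. Totaro, \emph{Complex varieties with infinite Chow groups
modulo $2$}, Ann. of Math. 183 (2016).

\end{thebibliography}

\end{document}
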